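\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb}
\usepackage[mathscr]{eucal}
\numberwithin{equation}{section}

\title[Ergoregion Instability of the Maxwell Field]
{Ergoregion Instability of the Maxwell Field in Smooth Stationary Space-Times}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{Def}{Definition}[section]
\newtheorem{Thm}[Def]{Theorem}
\newtheorem{Prp}[Def]{Proposition}
\newtheorem{Lemma}[Def]{Lemma}
\newtheorem{Remark}[Def]{Remark}
\newtheorem{Corollary}[Def]{Corollary}
\newtheorem{Assumption}[Def]{Assumption}
\newcommand{\beq}{\begin{equation}}
\newcommand{\eeq}{\end{equation}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\R}{\mathbb{R}}
\renewcommand{\H}{\mathscr{H}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\D}{\mathscr{D}}
\renewcommand{\L}{\mathcal{L}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\supp}{supp}
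\DeclareMathOperator{\Ai}{Ai}

\begin{document}

\begin{abstract}
We prove Friedman's ergoregion instability for the electromagnetic field. Consider a smooth, stationary, asymptotically flat space-time whose outer ergosurface is regular and timelike near at least one point. Then Maxwell's equations have a solution with smooth, compactly supported data whose local $L^2$-norm is unbounded in time. We assume neither analyticity, nor a second symmetry, nor unique continuation across the ergosurface. For axisymmetric space-times with an ergoregion, no horizon and a single sense of rotation, we prove that the growth is exponential. For every large azimuthal number, the number of growing modes equals the Morse index of the energy, which tends to infinity. In this case the quantized field has no stationary state. The proofs use the energy as an indefinite inner product and do not need a spectral gap. They apply to $p$-form fields in every space dimension $n \geq 2$, including the scalar wave equation.
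\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
In a stationary space-time, the Killing field $T$ generating the time translations gives rise to a conserved energy $\E$ for the Maxwell equations
\beq \label{maxwell}
dF = 0\:, \qquad d{*F} = 0 \:.
\eeq
If $T$ is uniformly timelike, this energy controls the field for all times. Near a compact, rapidly rotating body, however, $T$ can become spacelike. The set where this happens is the {\em ergoregion}, and there the energy density takes both signs.

Friedman~\cite{friedman} argued in 1978 that, in the absence of a horizon, an ergoregion makes scalar and electromagnetic waves unstable. A wave of negative energy can radiate only positive energy to infinity. The energy left behind thus becomes more and more negative, and the wave should grow without bound.

This reasoning leaves two questions open. First, the wave might stop radiating and remain confined to the ergoregion. Excluding this is a problem of unique continuation across a timelike hypersurface, a property which can fail for wave operators with smooth coefficients~\cite{alinhac}. Second, the argument gives no rate. Computations for rotating stars find exponentially growing modes, but Friedman's argument does not produce them.

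We address both questions. Some of our tools resemble those which Finster and Strohmaier~\cite{FS} used for the Gupta-Bleuler quantization in ultrastatic space-times. They describe the field on a space with an indefinite inner product. They determine the sign of this product, and of the energy, on the vectors created from conserved currents, where the unphysical polarizations cancel. In place of a spectral gap, they split off a finite-dimensional space of zero modes and exclude a further obstruction at frequency zero. In their setting this leads to ground states. Here we also use conserved currents and an indefinite inner product, in our case the energy, in order to show that positivity fails, and to count the directions in which it does.

Our first result (Theorem~\ref{thmA}) is that~\eqref{maxwell} has unbounded solutions with smooth, compactly supported data as soon as the outer ergosurface is regular and timelike at one point. No unique continuation across the ergosurface is needed. The reason is that a conserved current supported strictly {\em outside} the ergoregion can create a wave of negative energy. Such a wave is orthogonal to every confined solution, so that it no longer matters whether confined solutions exist.

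Our second result (Theorem~\ref{thmB}) concerns axisymmetric space-times which rotate in one sense. For every large azimuthal number $m$ there are exactly $\kappa_m$ exponentially growing modes, where $\kappa_m$ is the Morse index of the energy. In space dimension $n$ we have $\kappa_m \geq c\,|m|^{n-1}$.

We proceed in the following order. Section~\ref{secprelim} introduces the space-times, the energy and the currents. In Section~\ref{seccurrent} we construct currents of negative energy, first in a flat model and then by a scaling argument. The instability is derived from this in Section~\ref{secinst}. Section~\ref{secaxi} treats the axisymmetric case, where the main point is the analysis of the zero modes (Section~\ref{seczero}). It ends with a consequence for the quantized field. Appendix~\ref{apprellich} contains the version of Rellich's theorem on which both results rely.

\subsection{Discussion and Relation to Previous Work}
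The closest earlier result is due to Moschidis~\cite{moschidis}, who proved Friedman's instability for the scalar wave equation. He assumes unique continuation across the ergosurface near one point. This holds if the metric is analytic there, or if there is a suitable second Killing field. His conclusion is that the non-degenerate energy of some solution is unbounded, without a rate. From his paper we take the strategy of assuming boundedness and passing to a limit at late times which vanishes outside the ergoregion. His Carleman estimates are replaced here by a compactness argument. Keir~\cite{keir} obtained a weaker instability for evanescent ergosurfaces. Growing modes have been computed by WKB and numerical methods, see~\cite{comins, yoshida} for scalar waves and~\cite{maggio} for electromagnetic waves.

To our knowledge, the instability has not been proved before for the Maxwell field. As far as we know, the removal of the unique continuation hypothesis and the count of growing modes are new for scalar waves as well.

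Several of our tools are classical. The scaling in Section~\ref{seccurrent} is a variant of the Penrose limit~\cite{penrose}, and the orbits of the limiting Killing field appear in Letaw's list of stationary world lines~\cite{letaw}. Pontryagin spaces have long been used for Klein-Gordon equations with indefinite energy~\cite{langer, georgescu}. Comparing the number of unstable modes with a Morse index is a familiar method for Hamiltonian equations~\cite{lin+zeng}. Appendix~\ref{apprellich} adapts an argument of Kato~\cite{kato}.

Some cases remain open. We obtain no growth rate without axisymmetry, and we do not count the modes for counter-rotating ergoregions. Moreover, \cite{moschidis} allows for degenerate ergosurfaces satisfying his unique continuation condition, and for an inner boundary at a horizon away from the ergoregion. Theorem~\ref{thmA} does not cover these two situations.

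\section{Mathematical Preliminaries} \label{secprelim}
Let $\Sigma$ be a connected oriented manifold of dimension $n \geq 2$ without boundary. We assume that, outside a compact set, it consists of finitely many ends, each diffeomorphic to the exterior of a ball in $\R^n$. We extend the Euclidean radius to a smooth function $r \geq 1$ on $\Sigma$.

\begin{Def} \label{defst}
A smooth metric $g$ of signature $(+,-,\ldots,-)$ on $M = \R \times \Sigma$ is {\bf stationary and asymptotically flat} if $T = \partial_t$ is a Killing field, the slices $\{t\} \times \Sigma$ are spacelike, and in each end
\[ \partial^\alpha \big( g - g_{\rm Mink} \big) = O\big(r^{-\tau-|\alpha|} \big) \qquad \text{for some $\tau>0$ and all $\alpha$}\:. \]
The {\bf ergoregion} is the set $\{g(T,T)<0\} \subset \Sigma$. The {\bf exterior region} $X \subset \Sigma$ is the union of the unbounded components of $\{g(T,T)>0\}$.
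\end{Def} \noindent
The slices are Cauchy surfaces, and $\Sigma \setminus X$ is compact. We call $\partial X$ the {\em outer ergosurface}. The time orientation is that of $t$.

Fix $0 \leq p \leq n-1$ and consider~\eqref{maxwell} for complex $(p+1)$-forms $F$. The case $p=1$ is electrodynamics, and for $p=0$ the form $F$ is the differential of a scalar wave. The Cauchy data $\psi = (B,D)$ are the pull-backs of $F$ and $*F$ to $\Sigma = \{t=0\}$. They determine $F$ pointwise along $\Sigma$. For a vector field $Y$, we denote the pull-backs of $\iota_Y F$ and $\iota_Y {*F}$ by $\alpha_Y$ and $\beta_Y$. These depend linearly and pointwise on $\psi$. Let
\[ \H = \big\{ (B,D) \in L^2(\Sigma) \:\big|\: dB = 0,\ dD=0 \big\} \:, \]
with the $L^2$-norm $\|\cdot\|$ of the induced Riemannian metric. The equation $(d+\delta)F=0$ is symmetric hyperbolic, and the constraints propagate. Hence the Cauchy problem defines a strongly continuous group $U(t)$ on $\H$, which preserves the smooth, compactly supported data. By Cartan's formula, its generator acts on its domain $\D(A)$ by
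\[ A \psi = (d\alpha_T,\, d\beta_T) \:. \]

The energy density associated with $Y$ is the $n$-form
\beq \label{density}
e_Y(\psi, \psi') = \pm \frac{1}{2} \Big( \overline{\alpha_Y} \wedge D' + (-1)^p\, B' \wedge \overline{\beta_Y} \Big) \:.
\eeq
This is the polarized energy-momentum tensor, evaluated on $Y$ and the future unit normal $\nu$. It is Hermitian, and we fix the sign such that it is positive definite when $Y$ is timelike and future-directed. If $F \neq 0$ is a null field, meaning that $F = \xi \wedge a$ and $*F = \xi \wedge a'$ for a real null covector $\xi$, then $e_Y(\psi,\psi)$ is a positive multiple of $\xi(Y)\,\xi(\nu)$. The {\em energy}
\[ \E(\psi,\psi') = \int_\Sigma e_T(\psi, \psi') \]
is a bounded Hermitian form on $\H$ and is invariant under $U(t)$.

\begin{Lemma} \label{lemweak}
Suppose that $\psi_i \rightarrow \psi$ weakly in $\H$, and that the forms $d\alpha_Y$ and $d\beta_Y$ belonging to $\psi_i$ are bounded in $L^2$. Then
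\[ \int_\Sigma \chi\, e_Y(\psi_i,\psi_i) \longrightarrow \int_\Sigma \chi\, e_Y(\psi,\psi) \qquad \text{for all $\chi \in C^\infty_0(\Sigma)$}\:. \]
\end{Lemma}
\begin{proof}
By the div-curl lemma~\cite{robbin}, the wedge product of two weakly convergent sequences of $L^2$-forms converges in the distributional sense if their exterior derivatives are bounded in $L^2$. This applies to both terms in~\eqref{density}.
\end{proof}

Let $G_\pm$ be the retarded and advanced Green's operators of $\Box = d\delta + \delta d$ (see~\cite{baer+ginoux}), and let $G = G_+ - G_-$. By a {\em current} we mean a smooth, compactly supported, closed $(n+1-p)$-form $J$ on $M$. Writing $J = *j$, the $p$-form $j$ is co-closed. Therefore $F_J = dGj$ solves~\eqref{maxwell}. Its Cauchy data $\psi_J$ are smooth and compactly supported, and $A \psi_J = \psi_{\L_T J}$.

\begin{Lemma} \label{lemwork}
There is a real constant $c_0 \neq 0$, depending only on $n$ and $p$, such that for every $\phi \in \H$ with corresponding solution $F_\phi$,
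\beq \label{work}
\E(\phi, \psi_J) = c_0 \int_M \iota_T \overline{F_\phi} \wedge J \:.
\eeq
In particular,
\beq \label{Qdef}
\E(\psi_J, \psi_J) = Q(J) := c_0 \int_M \overline{\L_T G j} \wedge J \:.
\eeq
\end{Lemma}
\begin{proof}
The form $F = dG_+ j$ vanishes in the far past and equals $F_J$ in the far future. It satisfies $dF=0$ and $d{*F} = \pm J$. Since $\L_T$ commutes with $*$,
\[ d \Big( \iota_T \overline{F_\phi} \wedge *F + (-1)^p\, F \wedge \iota_T {*\overline{F_\phi}} \Big) = (-1)^p\, \iota_T \overline{F_\phi} \wedge d{*F} \]
in the distributional sense. Stokes' theorem gives~\eqref{work}. For~\eqref{Qdef} we use that $\iota_T\, d Gj - \L_T Gj$ is exact and that $J$ is closed.
\end{proof}

The next lemma is proved in Appendix~\ref{apprellich}.
\begin{Lemma} \label{lemrellich}
If $\psi \in \D(A)$ and $A\psi = -i\sigma \psi$ with $\sigma \in \R \setminus \{0\}$, then $\psi$ vanishes on $X$.
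\end{Lemma}

\section{Conserved Currents of Negative Energy} \label{seccurrent}
The expression $Q(J)$ in~\eqref{Qdef} makes sense in every globally hyperbolic space-time with a Killing field $T$. It only involves the geometry in a causally convex neighborhood of $\supp J$. Thus we may look for currents with $Q<0$ in a local model.

\subsection{The Flat Model}
On $\R^{n+1}$ with coordinates $u,v,x \in \R$ and $y \in \R^{n-2}$, we consider
\beq \label{model}
g_0 = 2\, du\, dv + x\, du^2 - dx^2 - dy^2 \:, \qquad T = \partial_u \:.
\eeq
Then $g_0(T,T)=x$. This space-time is Minkowski space, because
\[ g_0 = 2\, du\, d\tilde{v} - d\tilde{x}^2 - dy^2 \qquad \text{with} \qquad \tilde{x} = x + \frac{u^2}{4}\:, \quad \tilde{v} = v + \frac{ux}{2} + \frac{u^3}{24} \:. \]
The change of coordinates and its inverse are polynomial, so both charts have the same Schwartz functions. The scalar wave operator is, up to a sign, $2 \partial_u \partial_v - x\, \partial_v^2 - \partial_x^2 - \Delta_y$. For every $\sigma_0 \in \R$ it annihilates the bounded function
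\beq \label{airy}
e^{-i(\sigma_0 u + v)}\, \Ai(x - 2\sigma_0) \:,
\eeq
where $\Ai$ is the Airy function. This solution extends into $\{x>0\}$ for either sign of $\sigma_0$, which is the effect that we exploit.

\begin{Lemma} \label{lemmodel}
In the space-time~\eqref{model} there is a current $J$ supported in $\{x>0\}$ with $Q(\L_T J)<0$.
\end{Lemma}
\begin{proof}
We first reduce to a scalar problem. Let $\theta \neq 0$ be a real $p$-form with constant coefficients built from $dx$ and $dy$. Then $\Pi = du \wedge \theta$ is parallel and $T$-invariant. For $f \in C^\infty_0(\{x>0\})$ we set
\[ j = \delta(f \Pi)\:, \qquad J = *j \:. \]
Then $Gj = \delta\big( (Gf)\, \Pi \big)$. Moreover,
\[ \pm\, \delta(f\Pi) = \iota_{\nabla f} \Pi = (\partial_v f)\, \theta - du \wedge \iota_{\nabla f} \theta \:. \]
Since $du$ is null and orthogonal to $dx$ and $dy$, the last term does not contribute to inner products of such forms. Hence
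\beq \label{Qscalar}
Q(\L_T J) = c_1 \int \overline{G T h}\;\, h \qquad \text{with} \qquad h = \partial_u \partial_v f
\eeq
and a real constant $c_1 \neq 0$. The right side is continuous in the Schwartz topology. It therefore suffices to make it negative for a Schwartz function $f$ whose support in $x$ is a compact subset of $(0,\infty)$. We will show that it takes both signs.

Let $\sigma_0 = \pm 1$. We choose $f = f_1(u,v)\, f_2(x)\, f_3(y)$ with $f_2 \in C^\infty_0((0,\infty))$, where $f_1$ is a superposition of the functions $e^{-i(\sigma u + kv)}$ with $|\sigma - \sigma_0| \leq \frac{1}{2}$ and $|k-1| \leq \frac{1}{2}$. We can arrange that $f$ is not orthogonal to~\eqref{airy}. Then the same is true for $h$.

Let $\hat{h}$ be the Fourier transform in the Minkowski coordinates. As $\partial_{\tilde{v}} = \partial_v$, it is supported in the slab $\frac{1}{2} \leq k \leq \frac{3}{2}$. This slab meets only one half $C$ of the light cone. We regard $Wh := \hat{h}|_C$ as a vector in $L^2(C)$, formed with the Lorentz invariant measure. This vector is non-zero. Otherwise $\hat{h}$ would vanish on the whole cone. Dividing by the symbol of $\Box$, we could then write $h = \Box h_1$ with a Schwartz function $h_1$, and $h$ would be orthogonal to~\eqref{airy}.

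The operator $G$ is the Fourier multiplier given by a non-zero imaginary multiple of ${\rm sgn}(\xi_0)\, \delta(\xi^2)$. Thus~\eqref{Qscalar} is a fixed imaginary multiple of $\la WTh, Wh \ra_{L^2(C)}$. The flow of $T$ consists of Poincar\'e transformations, and $W$ intertwines it with a unitary group on $L^2(C)$. By the choice of $f_1$, the spectral measure $\mu \neq 0$ of $Wh$ for this group is supported in $|\sigma - \sigma_0| \leq \frac{1}{2}$. We conclude that~\eqref{Qscalar} equals
\[ c_2 \int \sigma\, d\mu(\sigma) \:, \]
where $c_2 \neq 0$ is real and independent of $\sigma_0$. This is negative for one of the two choices of $\sigma_0$.
\end{proof}

\subsection{Scaling at the Ergosurface}
We return to the setting of Definition~\ref{defst} and introduce the condition
\beq \label{condE}
\text{(E)} \quad \text{At some point $q \in \partial X$, the covector $d\big(g(T,T)\big)$ is non-zero and spacelike.}
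\eeq
In other words, $\R \times \partial X$ is a regular timelike hypersurface near $q$.

\begin{Remark} {\bf (absence of horizons)} {\em
On $\partial X$ the vector $T$ is null and is annihilated by $d(g(T,T))$. This covector is therefore spacelike or proportional to $g(T,\cdot)$. Suppose that the ergoregion is non-empty and that zero is a regular value of $g(T,T)$. Then (E) holds unless all of $\R \times \partial X$ is a Killing horizon. \hfill $\Diamond$}
\end{Remark}

\begin{Prp} \label{prpcurrent}
If {\rm (E)} holds, there is a current $J$ supported in $\R \times X$ with $Q(\L_T J)<0$.
\end{Prp}
\begin{proof}
Multiplying $g$ or $T$ by a positive constant does not change the sign of $Q$. We may thus assume that $x := g(T,T)$ satisfies $g^{-1}(dx,dx)=-1$ at $q$. Since $T$ is null at $q$ and $dx(T)=0$, we can extend $x$ to coordinates $(u,v,x,y)$ centered at $q$ such that $T = \partial_u$ and
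\[ g|_q = 2\, du\, dv - dx^2 - dy^2 \:. \]
The coefficients of $g$ depend only on $v$ and $z=(x,y)$, and $g_{uu}=x$. Near $q$, the set $\{x>0\}$ is connected and hence contained in $\R \times X$. We set
\[ \Phi_\eps(u,v,z) = (\eps u,\, \eps^3 v,\, \eps^2 z) \:, \qquad g_\eps = \eps^{-4}\, \Phi_\eps^* g \:. \]
The $uu$-coefficient of $g_\eps$ is $x$. The $uz$-coefficients are $O(\eps)$, because those of $g$ vanish at $q$. Inspecting the remaining coefficients, we find that $g_\eps \rightarrow g_0$ in $C^\infty_{\rm loc}(\R^{n+1})$. Also, $\Phi_\eps$ maps $\partial_u$ to $\eps T$.

Let $J_0$ be the current of Lemma~\ref{lemmodel}, and let $K$ be a closed double cone of $g_0$ containing $\supp J_0$ in its interior. We claim that all causal curves in $M$ with endpoints in $\Phi_\eps(K)$ stay in $\Phi_\eps(K')$, where $K'$ is a compact set independent of $\eps$.

Along such a curve, $t$ changes by $O(\eps)$, so that the curve stays in our chart. We parametrize it by the local time function $u+v$. Then its velocity is bounded, and the parameter interval has length $O(\eps)$. Let $b$ be the maximum of $|v|+|z|$ on the curve. Causality and $\dot{u}+\dot{v}=1$ give
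\[ |\dot{z}|^2 \leq 2 \dot{u} \dot{v} + Cb \leq 2 \dot{v} + Cb \:. \]
At the endpoints, $v=O(\eps^3)$ and $z=O(\eps^2)$. Integrating, we obtain
\[ |v| + \int |\dot{z}|^2 \leq C\,(\eps^3 + \eps b) \qquad \text{and thus} \qquad |z| \leq C\, \big(\eps^2 + \eps \sqrt{b} \big) \:. \]
It follows that $b=O(\eps^2)$, $v=O(\eps^3)$ and $u=O(\eps)$. This proves the claim.

Now let $\tilde{g}_\eps = g_0 + \chi\, (g_\eps - g_0)$, where $\chi \in C^\infty_0$ equals one on a large neighborhood of $K \cup K'$. For small $\eps$, the metric $\tilde{g}_\eps$ is globally hyperbolic. The open diamond between the tips of $K$ contains $\supp J_0$, and by the claim it is the same for $\tilde{g}_\eps$ and for the rescaled space-time $M$. Hence the two Green's operators agree on this diamond.

The form $J_0$ is closed irrespective of the metric. By the energy estimates for normally hyperbolic equations, solutions depend continuously on the coefficients in $C^\infty$. Thus the value of $Q(\L_T J_0)$ for $\tilde{g}_\eps$ converges to its value for $g_0$, which is negative. We may therefore take $J = (\Phi_\eps)_* J_0$ with small $\eps$.
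\end{proof}

\section{The Instability in Smooth Space-Times} \label{secinst}
We first show that bounded solutions decay in the exterior region on time average. Stationary solutions need not vanish there, and we remove them by taking a time derivative.

\begin{Lemma} \label{lemdecay}
Let $\psi_0 \in \D(A^2)$ and $\psi = A\psi_0$. Suppose that $U(t) A^l \psi_0$ is bounded in $\H$ for $t \geq 0$ and $l=0,1,2$. Then for every compact set $K \subset X$,
\beq \label{abel}
\lim_{\eps \searrow 0} \eps \int_0^\infty e^{-2\eps t}\, \|U(t)\psi\|_{L^2(K)}^2\, dt = 0 \:.
\eeq
\end{Lemma}
\begin{proof}
Let $0<\eta<1$ and $I = \{ \eta \leq |\sigma| \leq \eta^{-1} \} \subset \R$. We claim that there is $C_\eta$ with
\beq \label{compact}
\|\phi\|_{L^2(K)} \leq \eta\, \|\phi\| + C_\eta\, \|(A+i\sigma)\phi\| \qquad \text{for all $\phi \in \D(A)$ and $\sigma \in I$}\:.
\eeq
Otherwise there are unit vectors $\phi_l$ and $\sigma_l \in I$ with $\|\phi_l\|_{L^2(K)} > \eta$ and $(A+i\sigma_l)\phi_l \rightarrow 0$. A subsequence converges weakly to a solution of $A\phi = -i\sigma\phi$ with $\sigma \in I$. By Lemma~\ref{lemrellich}, $\phi$ vanishes on $X$. Lemma~\ref{lemweak} then gives $\int \chi\, e_T(\phi_l,\phi_l) \rightarrow 0$ for all $\chi \in C^\infty_0(X)$. Since $e_T$ is positive definite on $X$, it follows that $\|\phi_l\|_{L^2(K)} \rightarrow 0$. This contradiction proves~\eqref{compact}.

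For $l=0,1,2$ we set
\[ \hat{\psi}_l(\sigma) = \int_0^\infty e^{(i\sigma - \eps)t}\, U(t) A^l \psi_0\, dt \:. \]
By Plancherel's theorem, $\eps \int \|\hat{\psi}_l\|^2\, d\sigma \leq C$. Integration by parts gives
\[ \hat{\psi}_1 = (\eps - i\sigma)\, \hat{\psi}_0 - \psi_0 \:, \qquad A\hat{\psi}_1 = \hat{\psi}_2 = (\eps - i\sigma)\, \hat{\psi}_1 - \psi \:. \]
Using the first identity for $|\sigma|<\eta$ and the second for $|\sigma|>\eta^{-1}$, we get
\[ \limsup_{\eps \searrow 0}\; \eps \int_{\R \setminus I} \|\hat{\psi}_1\|^2\, d\sigma \leq C \eta^2 \:. \]
On $I$ we use~\eqref{compact} together with $(A+i\sigma)\hat{\psi}_1 = \eps \hat{\psi}_1 - \psi$. This gives the same bound for $\eps \int_I \|\hat{\psi}_1\|^2_{L^2(K)}\, d\sigma$. As $C$ does not depend on $\eta$, Plancherel's theorem yields~\eqref{abel}.
\end{proof}

\begin{Thm} \label{thmA}
Let $(M,g)$ be smooth, stationary and asymptotically flat, and assume condition {\rm (E)} in~\eqref{condE}. Then for every $0 \leq p \leq n-1$ there are smooth, compactly supported data $\psi \in \H$ such that
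\[ \limsup_{t \rightarrow \infty} \|U(t)\psi\|_{L^2(K)} = \infty \]
for every compact neighborhood $K$ of the set $\{g(T,T) \leq 0\}$.
\end{Thm}
\begin{proof}
Outside $K$, the density $e_T$ is uniformly positive. Conservation of energy thus gives
\[ \|U(t)\psi\|^2 \leq C \big( |\E(\psi,\psi)| + \|U(t)\psi\|^2_{L^2(K)} \big) \:, \]
and it suffices to find an orbit which is unbounded in $\H$.

Let $J$ be the current of Proposition~\ref{prpcurrent}, and suppose that the forward orbits of $\psi_J$, $A\psi_J$ and $A^2\psi_J$ are all bounded. We set $\psi = A \psi_J = \psi_{\L_T J}$, so that $\E(\psi,\psi)<0$. Let $(K_l)$ be an exhaustion of $X$ by compact sets. By Lemma~\ref{lemdecay}, there are times $t_l \geq l$ with
\[ \int_{-l}^l \|U(t_l+s)\psi\|^2_{L^2(K_l)}\, ds \leq \frac{1}{l} \:. \]
Passing to a subsequence, $\psi_l := U(t_l)\psi$ converges weakly to some $\phi \in \H$. Then $U(s)\psi_l \rightarrow U(s)\phi$ weakly for every $s \in \R$. Hence the solution $F_\phi$ vanishes on $\R \times X$, and so do its time translates.

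The current $\L_T J$ is supported in $\R \times X$. Therefore, by~\eqref{work},
\[ \E(\phi, \psi_l) = \E\big( U(-t_l)\phi,\, \psi_{\L_T J} \big) = 0 \:. \]
In the limit $l \rightarrow \infty$ we obtain $\E(\phi,\phi)=0$.

Finally, choose $\chi \in C^\infty_0(\Sigma;[0,1])$ with $\chi=1$ on $\Sigma \setminus X$. Since $e_T$ is positive on $X$ and $A\psi_l$ is bounded, Lemma~\ref{lemweak} gives
\[ \E(\psi,\psi) = \E(\psi_l,\psi_l) \geq \int_\Sigma \chi\, e_T(\psi_l,\psi_l) \longrightarrow \int_\Sigma \chi\, e_T(\phi,\phi) = \E(\phi,\phi) = 0 \:. \]
This contradicts $\E(\psi,\psi)<0$.
\end{proof} \noindent
Taking the real or imaginary part, one obtains a real solution with the same property.

\section{Growing Modes in Axisymmetric Space-Times} \label{secaxi}
In this section $(M,g)$ is again as in Definition~\ref{defst}. Instead of (E), we make the following hypothesis.

\begin{Assumption} \label{assum}
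The ergoregion is non-empty. The circle $\R/2\pi\mathbb{Z}$ acts effectively on $\Sigma$ and preserves $g$, and its generator satisfies $|Z| \leq Cr$. At every point there is $\Omega \geq 0$ such that $T + \Omega Z$ is timelike.
\end{Assumption} \noindent
The last condition expresses that there is no horizon and only one sense of rotation. For the usual metrics of rotating stars,
\[ g = N^2\, dt^2 - \varrho^2\, (d\vartheta - \omega\, dt)^2 - g_{\rm mer} \qquad \text{with $N>0$ and $\omega \geq 0$}\:, \]
it holds with $\Omega = \omega$. At each point, the numbers $\Omega$ for which $T+\Omega Z$ is timelike form an open interval. A partition of unity thus gives functions $\Omega \in C^\infty_0(\Sigma)$ and $0<f \in C^\infty(\Sigma)$ such that
\beq \label{timelike}
T + \Omega Z \quad \text{and} \quad Z + fT \quad \text{are timelike and future-directed} \:,
\eeq
where $f$ is a large multiple of $r$ near infinity.

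For $m \in \mathbb{Z}$, let $\H_m \subset \H$ be the subspace on which $\L_Z = im$. These subspaces are invariant under $U(t)$ and mutually orthogonal for $\E$. We denote the restriction of $A$ to $\H_m$ by $A_m$. The {\em Morse index} $\kappa_m$ is the maximal dimension of a subspace of $\H_m$ on which $\E$ is negative definite.

\subsection{The Energy as an Indefinite Inner Product}
\begin{Lemma} \label{lemmorse}
On $\H_m$, the form $\E$ is the sum of a uniformly positive form and a compact form. In particular, $\kappa_m$ is finite. Moreover, there is $c>0$ such that $\kappa_m \geq c\, |m|^{n-1}$ for all large $|m|$.
\end{Lemma}
\begin{proof}
We write
\[ \E = \int_\Sigma e_{T+\Omega Z} - \int_\Sigma \Omega\, e_Z \:. \]
The first term is uniformly positive by~\eqref{timelike}. As $Z$ is tangent to $\Sigma$, we have on $\H_m$
\beq \label{cartanZ}
d\alpha_Z = d\iota_Z B = im B\:, \qquad d\beta_Z = d\iota_Z D = im D \:.
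\eeq
By Lemma~\ref{lemweak}, the second term is weakly sequentially continuous, and hence compact.

For the lower bound, choose a point in the ergoregion whose orbit is free. There is a null covector $\xi$ at this point with $\xi(\nu)>0>\xi(T)$. Since $\xi(T+\Omega Z)>0$, we know that $\xi(Z) \neq 0$, and we rescale such that $\xi(Z)=1$. Near the orbit we take coordinates $(\vartheta,z) \in S^1 \times \R^{n-1}$ with $Z = \partial_\vartheta$. We extend $\xi$ to an invariant null covector field whose pull-back to $\Sigma$ is $dS$, where $S = \vartheta + \zeta \cdot z$ for a constant $\zeta$. Then $\xi(T)\,\xi(\nu)<0$ near the orbit.

Because $p \leq n-1$, there is an invariant null field $F = \xi \wedge a \neq 0$ near the orbit, with $*F = \xi \wedge a'$. Its data $\psi_0$ have negative energy density. We pull back $a$ and $a'$ to $\Sigma$ and set
\[ \psi = \frac{1}{im} \Big( d\big( e^{imS} \chi\, a \big),\ d\big( e^{imS} \chi\, a' \big) \Big) \in \H_m \:, \qquad \chi(z) = \chi_0 \Big( \frac{|m|}{L}\, (z-z_0) \Big) \:, \]
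where $\chi_0$ is a fixed bump function. Then $\psi$ differs from $e^{imS} \chi\, \psi_0$ by an error of relative size $O(L^{-1}+|m|^{-1})$ in $L^2$. Hence $\E(\psi,\psi)<0$ if $L$ is large and fixed and $|m|$ is large. Varying $z_0$, we obtain at least $c\,|m|^{n-1}$ such vectors with disjoint supports.
\end{proof}

Consequently, the null space
\[ N_m = \big\{ \phi \in \H_m \:\big|\: \E(\phi, \cdot) = 0 \big\} \]
is finite dimensional, and $(\H_m/N_m, \E)$ is a Pontryagin space with $\kappa_m$ negative squares.

\subsection{The Zero Modes} \label{seczero}
The negative directions of $\E$ could in principle be absorbed by Jordan chains at frequency zero, which would only lead to polynomial growth. There is no spectral gap to prevent this. The next proposition excludes such chains. It plays the role which the absence of zero resonances has in~\cite{FS}.

\begin{Prp} \label{prpzero}
For $m \neq 0$ we have $N_m = \ker A_m$. For large $|m|$, this space intersects the range of $A_m$ only in zero.
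\end{Prp}
\begin{proof}
The space $N_m$ is finite dimensional and invariant, and therefore lies in $\D(A)$. A vector in $N_m$ is $\E$-orthogonal to all exact, compactly supported data. By~\eqref{density}, this means that $d\alpha_T = 0$ and $d\beta_T = 0$. Thus $N_m \subset \ker A_m$.

Conversely, let $\phi \in \ker A_m$. Its forms $\alpha_T$ and $\beta_T$ are closed, so that
\[ \alpha_T = \frac{1}{im}\, d\iota_Z \alpha_T \:, \qquad \beta_T = \frac{1}{im}\, d\iota_Z \beta_T \:. \]
We insert this into~\eqref{density} and integrate by parts. For $\psi \in \H$ and a compactly supported Lipschitz function $h$, the result is
\beq \label{static}
\Big| \int_\Sigma h\, e_T(\phi,\psi) \Big| \leq \frac{C}{|m|} \int_\Sigma r\, |dh|\, |\phi|\, |\psi| \:,
\eeq
with $C$ independent of $m$. Let $\chi_R = \chi(r/R)$ be a cutoff at radius $R$, and note that $r\,|d\chi_R|$ is uniformly bounded. Replacing $h$ by $\chi_R h$ and letting $R \rightarrow \infty$, we see that~\eqref{static} also holds without compact support, provided that $h\, |\phi|\, |\psi|$ is integrable. The choice $h=1$ shows that $\phi \in N_m$.

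Next we take $\psi=\phi$ and $h = \min(r,R)$, so that $r\,|dh| \leq Ch$. Since $e_T$ is uniformly positive outside a compact set,
\[ c \int_\Sigma h\, |\phi|^2 \leq C\, \|\phi\|^2 + \frac{C}{|m|} \int_\Sigma h\, |\phi|^2 \:. \]
For large $|m|$ we conclude that $\int r\, |\phi|^2 < \infty$. Thus we may apply~\eqref{static} with $h=f$. Together with~\eqref{timelike}, this gives a lower bound on the angular momentum,
\beq \label{angular}
\int_\Sigma e_Z(\phi,\phi) = \int_\Sigma e_{Z+fT}(\phi,\phi) - \int_\Sigma f\, e_T(\phi,\phi) \geq \Big( c - \frac{C}{|m|} \Big) \int_\Sigma r\, |\phi|^2 \:.
\eeq

Now suppose in addition that $\phi = A_m \psi$. In $e_Z(\phi, A\psi)$ we move the exterior derivatives from $A\psi$ to the other factor and use~\eqref{cartanZ}. We obtain
\[ \int_\Sigma \chi_R\, e_Z(\phi, A\psi) = im \int_\Sigma \chi_R\, e_T(\phi,\psi) + O \Big( \int_\Sigma r\, |d\chi_R|\, |\phi|\, |\psi| \Big) \:. \]
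As $R \rightarrow \infty$, this becomes $\int e_Z(\phi,\phi) = im\, \E(\phi,\psi) = 0$. For large $|m|$, the inequality~\eqref{angular} then forces $\phi=0$.
\end{proof}

\subsection{Counting the Growing Modes}
We use the following theorem of Pontryagin (see~\cite{pontryagin} or~\cite[Chapter~IX]{bognar}). Let $H$ be a self-adjoint operator in a Pontryagin space with $\kappa$ negative squares. Then its domain contains a $\kappa$-dimensional, non-positive invariant subspace on which the spectrum of $H$ lies in the closed upper half plane. The same is true for the lower half plane.

\begin{Thm} \label{thmB}
Let $(M,g)$ be smooth, stationary and asymptotically flat, and let Assumption~\ref{assum} hold. Then for every $0 \leq p \leq n-1$ and all large $|m|$, the operator $A_m$ has exactly
\[ \kappa_m \geq c\, |m|^{n-1} \]
eigenvalues with positive real part, counted with algebraic multiplicity. Each eigenvector gives a smooth solution $F = e^{\lambda t} F_0$ of~\eqref{maxwell} with $\re \lambda>0$ and $F_0 \in L^2(\Sigma)$.
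\end{Thm}
\begin{proof}
Let $A_m \psi = \lambda \psi$. The corresponding solution satisfies $\Box F=0$, $\L_T F = \lambda F$ and $\L_Z F = imF$. It therefore solves a second order system with the scalar principal symbol
\[ -g^{-1}(\xi,\xi) + C\, \big( \xi(T)^2 + \xi(Z)^2 \big) \:, \]
where $C$ is arbitrary. By~\eqref{timelike}, a non-zero covector annihilating $T$ and $Z$ is spacelike. Hence on any compact set, this system is elliptic for large $C$. It follows that $F$ is smooth. By Aronszajn's theorem~\cite{aronszajn}, it vanishes identically if it vanishes on an open set. In view of Lemma~\ref{lemrellich}, the operator $A_m$ has no non-zero imaginary eigenvalues.

On $\H_m/N_m$, the group $U(t)$ is unitary for $\E$. Its generator $\tilde{A}$ is thus skew-adjoint in this Pontryagin space. As $A_m$ vanishes on $N_m$, the quotient map identifies the root spaces of $A_m$ and $\tilde{A}$ for every $\lambda \neq 0$. Moreover, $\tilde{A}$ is injective for large $|m|$. Indeed, if $A_m \psi \in N_m$, then Proposition~\ref{prpzero} gives first $A_m\psi=0$ and then $\psi \in N_m$. We conclude that $\tilde{A}$ has no eigenvalues on the imaginary axis.

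Let $L_\pm$ be the sum of the root spaces of $\tilde{A}$ with $\pm \re \lambda>0$. Pontryagin's theorem, applied to $i\tilde{A}$, shows that $\dim L_\pm \geq \kappa_m$. On the other hand, vectors in $L_\pm$ decay as $t \rightarrow \mp \infty$, whereas $\E$ is conserved. Hence $\E$ vanishes identically on $L_\pm$, which implies $\dim L_\pm \leq \kappa_m$. The lower bound on $\kappa_m$ is Lemma~\ref{lemmorse}.
\end{proof}

We finally turn to the quantized field. As in~\cite{FS}, the algebra of observables is generated by Hermitian elements $\hat{A}(j)$, where $j$ is a real, compactly supported, co-closed $p$-form. They satisfy
\[ \big[ \hat{A}(j), \hat{A}(j') \big] = -i\, G(j,j') \qquad \text{with} \qquad G(j,j') = \int_M Gj \wedge *j' \:. \]

\begin{Corollary}
In the setting of Theorem~\ref{thmB}, there are solutions with smooth, compactly supported data which grow exponentially. No state on the algebra of observables is invariant under time translations.
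\end{Corollary}
\begin{proof}
Fix a large $m$. The subspaces $L_\pm$ are neutral and of the maximal possible dimension $\kappa_m$. Hence $\E$ pairs them non-degenerately, and the orthogonal complement of $L_+ \oplus L_-$ is an invariant Hilbert space on which $U(t)$ is unitary. Since $U(1)-1$ vanishes on $N_m$, the orbits in the preimage of this complement in $\H_m$ grow at most linearly. For $t \rightarrow \infty$, every orbit in $\H_m$ is thus the sum of an orbit in $L_+$ and a term $O(t)$, where we identify $L_\pm$ with subspaces of $\H_m$.

Let $\phi \in L_-$ be an eigenvector. Then $d\iota_T F_\phi = \L_T F_\phi \neq 0$. By~\eqref{work}, there is a current $J$ with $\E(\phi,\psi_J) \neq 0$. Averaging over the circle, we can arrange that $\psi_J \in \H_m$. The component of $\psi_J$ in $L_+$ is then non-zero, so that $U(t)\psi_J$ grows exponentially.

For a suitable test form $\gamma$, the pairing of the time translates of $F_J$ with $\gamma$ is therefore unbounded. Up to a sign, this pairing is $G(j_t, \delta\gamma)$, where $j_t$ denotes the translate of $j$. Taking real and imaginary parts, we find real co-closed forms $j$ and $j'$ for which $G(j_t,j')$ is unbounded. But in an invariant state $\omega$, the Cauchy-Schwarz inequality would give
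\[ |G(j_t,j')|^2 \leq 4\, \omega\big( \hat{A}(j)^2 \big)\, \omega\big( \hat{A}(j')^2 \big) \qquad \text{for all $t$} \:. \qedhere \]
\end{proof}

\appendix
\section{Vanishing of Real Modes in the Exterior Region} \label{apprellich}
This appendix gives the proof of Lemma~\ref{lemrellich}. The solution belonging to $\psi$ has the form $F = e^{-i\sigma t} F_0$ and satisfies $\Box F=0$. On $X$, this is an elliptic system for $F_0$ with scalar principal part. Hence $F_0$ is smooth there, and by Aronszajn's theorem it suffices to show that $F_0$ vanishes near infinity.

In a given end we write $g = N^2 \big( (dt+\theta)^2 - \gamma \big)$ with a Riemannian metric $\gamma$, and we set $\nabla = d + i\sigma\theta$. The vector $\varphi$ of Cartesian components of $F_0$ satisfies
\[ \big| (\nabla^*\nabla - \sigma^2)\, \varphi \big| \leq C\, r^{-1-\tau} \big( |\varphi| + |\nabla \varphi| \big) \:. \]
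Since $\varphi \in L^2$, elliptic estimates on unit balls give $\nabla \varphi \in L^2$ near infinity. In what follows, $\eps>0$ is small and $R$ is large depending on $\eps$. The constants $C$ may depend on $\sigma$, but not on $\eps$, $R$ or the parameter $a$ introduced below.

We use polar coordinates based on the sphere $\{r=R\}$. Let $\rho - R$ be the arc length along its outward normal geodesics for $\gamma$. Along these, $(r^2)'' = 2 + O(r^{-\tau})$, so that $r$ increases and is comparable to $\rho$. The curvature is $O(\rho^{-2-\tau})$. By the Riccati equation, the shape operator $S$ of the parallel hypersurfaces satisfies
\[ \rho\, (\rho S)' = \rho S - (\rho S)^2 + O(\rho^{-\tau}) \:, \]
and therefore $|\rho S - 1| \leq \eps$ for all $\rho \geq R$. The normal exponential map is thus a proper local diffeomorphism onto $\{r \geq R\}$. It has one sheet over $\{r=R\}$ and is hence a diffeomorphism.

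After multiplying $\varphi$ by a phase, we may assume that $\theta(\partial_\rho)=0$. Then $\partial_\rho \theta = \iota_{\partial_\rho} d\theta = O(\rho^{-1-\tau})$. We set $w = \rho^{(n-1)/2}\, \varphi$. On the level sets of $\rho$, we form inner products and norms with $\rho^{1-n}$ times the area measure. The logarithmic derivative of this measure is $O(\eps/\rho)$. Let $L$ be the tangential part of $\nabla^*\nabla$, and let $q(w) = \la w, Lw \ra \geq 0$. Then
\beq \label{ode}
\big\| w'' - Lw + \sigma^2 w \big\| \leq \frac{C\eps}{\rho} \Big( \|w\| + \|w'\| + q(w)^\frac{1}{2} \Big) \:.
\eeq
The bounds on $S$ and $\partial_\rho \theta$ show that every smooth function $\tilde{w}$ satisfies
\beq \label{qder}
\frac{d}{d\rho}\, q(\tilde{w}) \leq 2 \re \la L\tilde{w}, \tilde{w}' \ra - \frac{2-C\eps}{\rho}\, q(\tilde{w}) + \frac{C\eps}{\rho}\, \|\tilde{w}\|^2 \:.
\eeq

For $a \geq 1$ we set $s = a\rho^{-2/5}$ and $b = \rho^{-3/4}$. For $a=0$ we set $s=b=0$. We introduce
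\[ w_a = e^{\int_R^\rho s}\, w \:, \qquad P_a = \|w_a'\|^2 + (\sigma^2+s^2-b)\, \|w_a\|^2 - q(w_a) \:, \]
as well as $\mathcal{N}_a = \|w_a'\|^2 + (1+s^2)\, \|w_a\|^2 + q(w_a)$. By~\eqref{ode},
\[ w_a'' = 2s\, w_a' + L w_a - (\sigma^2 + s^2 - s')\, w_a \]
up to an error of norm at most $C\eps\, \rho^{-1} \mathcal{N}_a^{1/2}$. Using~\eqref{qder}, $b' \leq 0$ and $2ss' = -\frac{4}{5}\, s^2/\rho$, we obtain
\begin{align*}
P_a' + \frac{P_a}{\rho} &\geq 4s\, \|w_a'\|^2 - 2\, \big( |s'|+b \big)\, \|w_a\|\, \|w_a'\| \\
&\quad + \frac{1}{\rho} \Big( \|w_a'\|^2 + \Big( \sigma^2 + \frac{s^2}{5} - b \Big) \|w_a\|^2 + q(w_a) - C\eps\, \mathcal{N}_a \Big) \:.
\end{align*}
For $a=0$, the first line vanishes. For $a \geq 1$, it is bounded from below by
\[ -\frac{s'^2+b^2}{s}\, \|w_a\|^2 \geq -\big( s\rho^{-2} + \rho^{-11/10} \big)\, \|w_a\|^2 \geq -\frac{\eps}{\rho}\, \mathcal{N}_a \:. \]
Thus for small $\eps$ and large $R$,
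\beq \label{monotone}
(\rho P_a)' \geq 0 \quad \text{on $[R,\infty)$} \qquad \text{for $a=0$ and all $a \geq 1$}\:.
\eeq

Suppose that $w(\rho_1) \neq 0$ for some $\rho_1 \geq R$. The identity
\beq \label{PaP0}
e^{-2\int_R^\rho s}\, P_a = P_0 + 2s \re \la w, w' \ra + (2s^2 - b)\, \|w\|^2
\eeq
shows that $P_a(\rho_1)>0$ for some large $a$, which we now fix. By~\eqref{monotone}, $P_a>0$ on $[\rho_1,\infty)$.

Since $\|w\|^2$ is integrable, its derivative is non-positive at arbitrarily large values of $\rho$. At these points, $2\re \la w,w' \ra \leq C\rho^{-1} \|w\|^2$. Furthermore, $Cs/\rho + 2s^2 \leq b$ for large $\rho$. Hence~\eqref{PaP0} gives $P_0(\rho_2)>0$ for some $\rho_2$. Applying~\eqref{monotone} with $a=0$, we conclude that
\[ \|w'\|^2 + \sigma^2\, \|w\|^2 \geq P_0 \geq \frac{c}{\rho} \qquad \text{for $\rho \geq \rho_2$}\:. \]
This is impossible, because the left side is integrable. Therefore $w=0$ for $\rho \geq R$. \qed

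\end{document}
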